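\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Exact Lagrangians in plumbings and Kac--Moody roots}
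\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed exact Lagrangians in the plumbing of copies of $T^\ast S^n$ according to an arbitrary quiver without loops. For even $n\geq 4$ we prove that the homology class of every connected exact spin Lagrangian of Maslov class zero is a root of the Kac--Moody root system of the quiver. The root is real precisely when the Lagrangian is a rational homology sphere, and otherwise the Euler characteristic is non-positive. This determines the homology classes of Lagrangian spheres in all of these plumbings. For every $n\geq 3$ and every quiver with no full subquiver of type $A_3$, we prove that each Lagrangian sphere is isomorphic in the Fukaya category to an iterated Dehn twist of a zero section. Both results cover infinitely many quivers of wild type. As an application, symplectomorphisms of these even-dimensional plumbings act on homology through the Weyl group, up to sign and graph automorphisms.
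\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsubsection{Main results}
Let $Q$ be a finite quiver without loops, with vertex set $Q_0$, and let $n\geq 3$. Let $X_Q$ be the $2n$-dimensional Weinstein manifold obtained by plumbing copies of $T^\ast S^n$ according to $Q$, with zero sections $S_v$ for $v\in Q_0$. Asplund \cite{Asp} used simplicial descent to identify the Chekanov--Eliashberg dg-algebra of the attaching link of $X_Q$ with the Ginzburg dg-algebra of $Q$. A basic purpose of such a computation is to find out which Lagrangians $X_Q$ contains. The computation turns Lagrangians into modules, but for most quivers the modules form a wild category and cannot be listed. We show that the modules coming from Lagrangians are nevertheless severely constrained.

We identify $H_n(X_Q;\Z)$ with $\Z^{Q_0}$ by sending $[S_v]$ to the basis vector $\alpha_v$. This is the root lattice of the Kac--Moody algebra of the underlying graph of $Q$. It contains the real roots, which are the Weyl group translates of the $\alpha_v$, and the imaginary roots, see Section~\ref{sec:roots}. By a \emph{brane} we mean a closed connected exact Lagrangian with vanishing Maslov class, equipped with a grading and a spin structure. Every closed connected spin Lagrangian with vanishing first Betti number can be made into a brane.

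Our first result is an analogue for Lagrangians of Kac's theorem on the dimension vectors of indecomposable quiver representations.

\begin{thm}[Theorem~\ref{thm:root}]\label{thm:introA}
Let $n\geq 4$ be even and let $Q$ be any quiver without loops. For every brane $L\subset X_Q$, exactly one of the following holds.
\begin{enumerate}
\item The class $[L]$ is a real root and $L$ is a rational homology sphere.
\item The class $[L]$ is an imaginary root and $\chi(L)\leq 0$.
\end{enumerate}
Conversely, every real root is the class of a Lagrangian sphere.
\end{thm}

In particular no brane is null-homologous, and no plumbing of this kind contains a Lagrangian $S^2\times S^2$, K3 surface or $\C P^3$. Theorem~\ref{thm:introA} also constrains the action of arbitrary symplectomorphisms on homology, see Corollary~\ref{cor:monodromy}.

Our second result classifies Lagrangian spheres in the Fukaya category. We say that $Q$ is \emph{$A_3$-free} if there are no three vertices $u,v,w$ with exactly one arrow between $u$ and $v$, exactly one between $v$ and $w$, and none between $u$ and $w$. Examples are all orientations of complete graphs, and all quivers in which adjacent vertices are joined by at least two arrows.

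\begin{thm}[Theorem~\ref{thm:spheres}]\label{thm:introB}
Let $n\geq 3$ and let $Q$ be $A_3$-free. Every spin Lagrangian rational homology sphere in $X_Q$ is isomorphic in the Fukaya category, up to a shift, to
\[
\tau_{v_1}^{\pm1}\cdots\tau_{v_r}^{\pm1}(S_v)
\]
for some vertices $v,v_1,\dots,v_r$, where $\tau_w$ is the Dehn twist along $S_w$.
\end{thm}

When $n$ is even the two theorems combine: for $A_3$-free $Q$, every brane of positive Euler characteristic is of this form. Fukaya categories are taken over $\C$ throughout.

\begin{rmk}[Scope]
We do not prove Theorem~\ref{thm:introB} for quivers containing $A_3$, and these include all trees with at least three vertices. For such quivers we obtain only Theorem~\ref{thm:introA}. The hypothesis is used once, in the inequality \eqref{eq:eigen}. We also do not determine which imaginary roots are represented by branes.
\end{rmk}

\subsubsection{Earlier work}
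Ritter \cite{Rit} showed that exact Lagrangians in four-dimensional ADE plumbings are spheres. In higher dimensions, Abouzaid and Smith \cite{AS} classified Maslov zero exact Lagrangians in the $A_2$ plumbing up to Floer-theoretic isomorphism, and Seidel \cite{SeiAm} studied the homology classes of Lagrangian homology spheres in type $A_m$. Li \cite{Li} proved homological non-triviality of odd-dimensional Lagrangian spheres in the presence of a cyclic dilation. Proper modules over the Ginzburg dg-algebras of general plumbings are studied in \cite{JKL}.

On the algebraic side, spherical objects were classified by Ishii and Uehara \cite{IU} in the two-dimensional case of affine type $A$. The two-dimensional Dynkin case is due to Bapat, Deopurkar and Licata \cite{BDL} and to Hara and Wemyss \cite{HW}. Keating and Smith \cite{KS} treated the smoothing of the conifold. These classifications concern finite or affine root systems. We are not aware of an earlier version of Theorem~\ref{thm:introA} or Theorem~\ref{thm:introB} for quivers of wild type.

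\subsection{Deforming a Lagrangian}
For Theorem~\ref{thm:introA} we deform the Ginzburg dg-algebra in the direction of a generic class $\lambda\in H^n(X_Q;\C)$ which vanishes on $[L]$. The module of $L$ extends over this deformation for degree reasons, and it remains non-zero. Its cohomology is then a module over a deformed preprojective algebra. Since $\lambda$ is generic, every simple module over that algebra has dimension vector proportional to $[L]$, and by a theorem of Crawley-Boevey \cite{CB} this dimension vector is a root.

The idea of simplifying a category by a generic deformation has several sources. It is used in \cite{Rit} for symplectic cohomology, in \cite{HMS} for K3 surfaces, and in \cite{CBVdB} for quiver representations.

\subsection{Untwisting a sphere}
For Theorem~\ref{thm:introB} we attach to a sphere $L$ the vector $m$ of ranks of its Floer cohomology with the cocores, and we try to decrease $m$ by Dehn twists. This strategy goes back to \cite{IU,AS}, and the rigidity statement which starts our argument is a version of Mukai's lemma \cite{Muk}.

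The difficulty is to choose a measure of size which has no false local minima. We use the value of a linear program built from the imaginary roots. At a minimum, linear programming duality gives an upper bound for the Cartan norm $(m,m)$. A bilinear form on an endomorphism algebra gives a lower bound for the same number. The two bounds contradict each other unless $L$ is isomorphic to a zero section.

\subsection*{Outline}
In Section~\ref{sec:modules} we recall root systems and set up an explicit model for the modules of branes. Theorem~\ref{thm:introA} is proved in Section~\ref{sec:classes} and Theorem~\ref{thm:introB} in Section~\ref{sec:spheres}. These two sections are independent of each other. Section~\ref{sec:applications} contains applications.

\section{Lagrangians and twisted modules}\label{sec:modules}

\subsection{Root systems}\label{sec:roots}
The \emph{Cartan form} on $\Z^{Q_0}$ is defined by $(\alpha_v,\alpha_v)=2$ and, for $v\neq w$, by letting $-(\alpha_v,\alpha_w)$ be the number of arrows between $v$ and $w$ in either direction. The Weyl group $W$ is generated by the reflections $\beta\mapsto\beta-(\beta,\alpha_v)\alpha_v$.

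The \emph{real roots} are the $W$-translates of the $\alpha_v$. The \emph{imaginary roots} are, up to sign, the $W$-translates of the non-zero vectors $\gamma\in\Z_{\geq0}^{Q_0}$ which have connected support and satisfy $(\gamma,\alpha_v)\leq0$ for all $v$. We use the following facts from \cite[Theorem 4.3 and Propositions 5.1, 5.2, 5.5]{Kac}.
\begin{itemize}
\item[(R1)] If $\beta$ is a real root, then $(\beta,\beta)=2$ and $\pm\beta$ are the only roots in $\Q\beta$. If $\beta$ is an imaginary root, then $(\beta,\beta)\leq0$ and every non-zero lattice point in $\Q\beta$ is an imaginary root.
\item[(R2)] Let $K\subset Q_0$ be connected. If the Cartan form is positive definite on $\R^K$, then $K$ spans a Dynkin diagram of type ADE. Otherwise there is a non-zero $\gamma_K\in\Z_{\geq0}^K$ with $(\gamma_K,\alpha_v)\leq0$ for all $v\in Q_0$.
\end{itemize}

Write $s(g)$ and $t(g)$ for the source and target of an arrow $g$. Let $\overline Q$ be the double of $Q$, which has an additional arrow $g^\ast\colon t(g)\to s(g)$ for each arrow $g$ of $Q$. For $\lambda\in\C^{Q_0}$, the \emph{deformed preprojective algebra} $\Pi^\lambda$ is the quotient of the path algebra of $\overline Q$ by the relation
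\begin{equation}\label{eq:preproj}
\sum_g(gg^\ast-g^\ast g)=\sum_v\lambda_ve_v .
\end{equation}
Taking traces shows that the dimension vector $\beta$ of a finite-dimensional $\Pi^\lambda$-module satisfies $\lambda\cdot\beta=0$.

\begin{thm}[{\cite[Theorem 1.2]{CB}}]\label{thm:CB}
The dimension vector of a finite-dimensional simple $\Pi^\lambda$-module is a positive root.
\end{thm}

\subsection{Twisted modules}
In this subsection and the next we allow any $n\geq2$. The Ginzburg dg-algebra $\G$ is freely generated over $\bigoplus_v\C e_v$ by the arrows $g$ in degree $0$, the arrows $g^\ast$ in degree $2-n$, and a loop $h_v$ of degree $1-n$ at each vertex. Its differential is given by
\[
dg=dg^\ast=0,\qquad \sum_v dh_v=\sum_g(gg^\ast-g^\ast g).
\]

It is convenient to describe $\G$-modules using the Koszul dual algebra $Z$. A basis of $Z$ consists of orthogonal idempotents $e_v$, an element $\xi_a\in e_{t(a)}Ze_{s(a)}$ for each arrow $a$ of $\overline Q$, and elements $x_v\in e_vZe_v$. Their degrees are
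\[
|e_v|=0,\qquad|\xi_g|=1,\qquad|\xi_{g^\ast}|=n-1,\qquad|x_v|=n .
\]
The only non-zero products of basis elements that do not involve an idempotent are
\[
\xi_g\xi_{g^\ast}=x_{t(g)},\qquad \xi_{g^\ast}\xi_g=(-1)^{n-1}x_{s(g)}.
\]

For finite-dimensional graded vector spaces $V=\bigoplus_vV_v$ and $V'=\bigoplus_vV'_v$ put
\[
\hom(V,V')=\bigoplus_{v,w}\Hom(V_v,V'_w)\otimes e_wZe_v=C^0\oplus C^1\oplus C^2 .
\]
Here $C^0$, $C^1$ and $C^2$ are the parts involving the $e_v$, the $\xi_a$ and the $x_v$, respectively. Composition follows the Koszul sign rule, and all commutators are graded commutators.

Define $\tr\colon\hom(V,V)\to\C$ to vanish on $C^0\oplus C^1$ and by $\tr(f\otimes x_v)=\str f$, where $\str$ is the supertrace. This functional is supported in degree $n$ and vanishes on commutators. Moreover
\begin{equation}\label{eq:pairing}
\hom(V,V')\times\hom(V',V)\longrightarrow\C,\qquad (f,f')\longmapsto\tr(ff'),
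\end{equation}
is a perfect pairing.

\begin{dfn}\label{dfn:twisted}
A \emph{twisted module} is a pair $E=(V,\delta)$, where $\delta\in\hom(V,V)$ has degree $1$ and $\delta^2=0$.

If $n$ is even and $\lambda\in\C^{Q_0}$, a \emph{$\lambda$-twisted module} is a pair $(V,\delta)$, where $V$ is only $\Z/2$-graded, $\delta$ is odd, and
\[
\delta^2=c_\lambda:=\sum_v\lambda_v\id_{V_v}\otimes x_v .
\]

In both cases $\Hom^\ast(E,E')$ denotes the cohomology of $\hom(V,V')$ with the differential $f\mapsto\delta'f-(-1)^{|f|}f\delta$. The \emph{class} of $E$ is $[E]=\sum_v(\sdim V_v)\alpha_v$, where $\sdim$ is the Euler characteristic.
\end{dfn}

The differential squares to zero in the second case because $c_\lambda$ is central. For even $n$, counting generators gives
\begin{equation}\label{eq:euler}
\sdim\Hom^\ast(E,E')=([E],[E']).
\end{equation}
We write $S_v$ also for the twisted module with $\delta=0$ and $V=\C$ placed at the vertex $v$ in degree $0$.

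Decompose
\begin{equation}\label{eq:delta}
\delta=\delta_0+\delta_1+\delta_2,\qquad \delta_1=\sum_aa\otimes\xi_a,\qquad\delta_2=\sum_vh_v\otimes x_v ,
\end{equation}
with $\delta_i\in C^i$. We call $E$ \emph{minimal} if $\delta_0=0$.

\begin{lma}\label{lma:minimal}
Every twisted or $\lambda$-twisted module $(V,\delta)$ is homotopy equivalent to a minimal one, whose underlying space is $H^\ast(V,\delta_0)$.
\end{lma}
\begin{proof}
We have $\delta_0^2=0$. Split $V=H\oplus P\oplus P'$ so that $\delta_0$ vanishes on $H\oplus P$ and maps $P'$ isomorphically onto $P$. The ideal $C^1\oplus C^2$ is nilpotent, so the block of $\delta$ from $P'$ to $P$ is invertible. Since $\delta^2$ is central, Gaussian elimination along this block splits off a contractible summand. The remaining summand has underlying space $H$ and is minimal.
\end{proof}

In terms of \eqref{eq:delta}, the equation $\delta^2=0$ says that $\delta_0$, the maps $a$ and the maps $(-1)^{n+1}h_v$ make $V$ into a dg-module over $\G$. The algebra $\G$ is the cobar construction of the dual of $Z$. Its standard two-term bimodule resolution shows that $\Hom^\ast(E,E')$ computes morphisms in the derived category of $\G$.

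The proof of Lemma~\ref{lma:minimal} also applies to infinite-dimensional $V$. Hence the homotopy category of twisted modules is the derived category of dg-modules over $\G$ with finite-dimensional total cohomology.

\subsection{Morphisms between minimal modules}
Let $E=(V,\delta)$ be minimal. The maps $a$ in \eqref{eq:delta} satisfy \eqref{eq:preproj}, with $\lambda=0$ in the $\Z$-graded case. They therefore make $V$ into a graded $\Pi^\lambda$-module. We write $h=\sum_vh_v$ and
\[
m(E)=\sum_v(\dim V_v)\,\alpha_v .
\]
Unlike the class $[E]$, this vector is counted without signs. For a general $E$ we define $m(E)$ using a minimal model.

Given minimal $E$ and $E'$, let $\sH^i(E,E')$ be the cohomology at $C^i$ of the complex
\[
C^0\longrightarrow C^1\longrightarrow C^2
\]
with the differential induced by $\delta_1$ and $\delta_1'$ alone. Thus $\sH^0(E,E')$ is spanned by the homogeneous maps $f=(f_v)$ with $a'f=(-1)^{|a||f|}fa$ for all arrows $a$. The space $\sH^1(E,E')$ classifies extensions of the underlying $\Pi^\lambda$-modules. The components $\delta_2$ and $\delta_2'$ induce a map
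\[
\partial\colon\sH^0(E,E')\longrightarrow\sH^2(E,E').
\]

\begin{lma}\label{lma:hom}
Let $E$ and $E'$ be minimal.
\begin{enumerate}
\item The pairing \eqref{eq:pairing} identifies $\sH^2(E,E')$ with the dual of $\sH^0(E',E)$, and
\[
\dim\sH^0(E,E')+\dim\sH^0(E',E)-\dim\sH^1(E,E')=(m(E),m(E')).
\]
\item Taking the $C^0$-component gives a surjection $\Hom^\ast(E,E')\to\ker\partial$ which is compatible with composition, and
\[
\dim\Hom^\ast(E,E')=\dim\ker\partial+\dim\sH^1(E,E')+\dim\coker\partial .
\]
\item Let $A=\sH^0(E,E)$ and define $\theta\colon A\to\C$ by $\theta(f)=\str(hf)$. For $E'=E$ we have $\dim\coker\partial=\dim\ker\partial$, and
\[
\ker\partial=\{f\in A\mid\theta([f,f'])=0\text{ for all }f'\in A\}.
\]
\end{enumerate}
\end{lma}
\begin{proof}
The pairing \eqref{eq:pairing} matches $C^i$ with $C^{2-i}$ and is compatible with the differentials. Together with the identity $\dim C^0-\dim C^1+\dim C^2=(m(E),m(E'))$, this gives (1).

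Part (2) is the spectral sequence of the filtration $C^2\subset C^1\oplus C^2\subset\hom(V,V')$. Its first page is $\sH^\ast(E,E')$, and its only remaining differential is $\partial$.

For (3), the source and target of $\partial$ have the same dimension by (1). For homogeneous $f,f'\in A$ we have
\[
\tr((\partial f)f')=\pm\str([h,f]f')=\pm\str(h[f,f']).\qedhere
\]
\end{proof}

\subsection{From branes to twisted modules}\label{sec:geometry}
Let $n\geq3$. We take $X_Q$ with the grading used in \cite[Section 4.3]{Asp}, and let $D_v$ be the cocore dual to $S_v$. We rely on the following results.

\begin{thm}\label{thm:input}
\begin{enumerate}
\item The wrapped Floer algebra of the cocores $D_v$ is quasi-isomorphic to $\G$. This is \cite[Corollary 4.16]{Asp} together with the surgery formula \cite{BEE}; see also \cite{KL}.
\item The cocores generate the wrapped Fukaya category of $X_Q$ \cite{CDGG,GPS}.
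\item For a brane $L$, the brane $\tau_v(L)$ is isomorphic in the derived Fukaya category to the cone of the evaluation map $HF^\ast(S_v,L)\otimes S_v\to L$ \cite[Corollary 17.17]{SeiBook}.
\end{enumerate}
\end{thm}

By (1) and (2), each brane $L$ determines a minimal twisted module $E_L$ with $V_v\cong HF^\ast(D_v,L)$, and this assignment is fully faithful on cohomology. Passing between left and right modules only reverses $Q$, which affects nothing below. In particular there is an isomorphism of graded algebras
\[
\Hom^\ast(E_L,E_L)\cong H^\ast(L;\C).
\]
We grade the zero sections so that they correspond to the twisted modules $S_v$. The Euler characteristic of $HF^\ast(D_v,L)$ is an intersection number, so $[E_L]=[L]$.

By (3), the Dehn twist $\tau_v$ corresponds to the twist functor $T_v$. This is an autoequivalence \cite{ST}, and
\begin{equation}\label{eq:twist}
T_vE=\Cone\big(\Hom^\ast(S_v,E)\otimes S_v\to E\big),\qquad
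T_v^{-1}E=\Cone\big(E\to\Hom^\ast(E,S_v)^\vee\otimes S_v\big)[-1].
\end{equation}

\section{Homology classes of Lagrangians}\label{sec:classes}

Throughout this section $n\geq4$ is even. We fix a twisted module $E=(V,\delta)$ with class $\alpha=[E]$, and assume that $R=\Hom^\ast(E,E)$ satisfies
\begin{equation}\label{eq:hyp}
R\text{ is graded commutative},\qquad R^0=\C,\qquad R^i=0\text{ for }i<0 .
\end{equation}
This holds for the module of a brane. By \eqref{eq:pairing}, the algebra $R$ has Poincar\'e duality in dimension $n$, and $\tr\colon R^n\to\C$ is an isomorphism. We write $d=[\delta,\cdot\,]$.

\subsection{Deformation of the module}

\begin{lma}\label{lma:deform}
Suppose that $\lambda\cdot\alpha=0$. Then there are elements $\delta^{(j)}\in\hom(V,V)$ of degree $1+j(n-2)$, for $j\geq1$, such that
\[
\tilde\delta=\delta+\sum_{j\geq1}\delta^{(j)}
\]
satisfies $\tilde\delta^2=c_\lambda$.
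\end{lma}
\begin{proof}
The element $c_\lambda$ is a cocycle of degree $n$ with $\tr c_\lambda=\lambda\cdot\alpha=0$. Hence $c_\lambda=d\delta^{(1)}$ for some $\delta^{(1)}$ of degree $n-1$.

Let $j\geq2$, and suppose that $\delta_t=\delta+t\delta^{(1)}+\dots+t^{j-1}\delta^{(j-1)}$ satisfies
\[
\delta_t^2=tc_\lambda+t^jr\mod t^{j+1}.
\]
The element $r$ has degree $2+j(n-2)$, which is larger than $n$. Since $[\delta_t,\delta_t^2]=0$ and $c_\lambda$ is central, we have $dr=0$. As $R$ vanishes above degree $n$, we can choose $\delta^{(j)}$ with $d\delta^{(j)}=-r$.

The space $\hom(V,V)$ is finite-dimensional, so $\delta^{(j)}=0$ for large $j$. We may therefore set $t=1$.
\end{proof}

All the $\delta^{(j)}$ are odd, so $\tilde E=(V,\tilde\delta)$ is a $\lambda$-twisted module of class $\alpha$. We next show that its endomorphism algebra is close to $R$.

\begin{lma}\label{lma:B}
The algebra $B=\Hom^\ast(\tilde E,\tilde E)$ is local, and $\dim B=\dim R$. For every non-zero two-sided ideal $I\subset B$, the quotient $B/I$ is graded commutative.
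\end{lma}
\begin{proof}
Filter $\hom(V,V)$ by the subspaces $F^i$ of elements of degree at least $i$. The differential $\tilde d=[\tilde\delta,\cdot\,]$ differs from $d$ by terms which raise degree by at least $n-1$. The associated multiplicative spectral sequence starts from $R$, and a non-zero differential would have to start in $R^0$ or end in $R^n$.

No differential starts in $R^0$, because the identity is $\tilde d$-closed. No differential ends in $R^n$, because $\tr$ vanishes on the image of $\tilde d$ and is injective on $R^n$. Thus $B$ is a filtered algebra with associated graded algebra $R$. In particular $\dim B=\dim R$, and $B$ is local with nilpotent maximal ideal $F^1B$.

We claim that $B/F^nB$ is graded commutative. The differential $\tilde d$ has degree $1$ modulo $n-2$, so $B$ is graded by $\Z/(n-2)$. It is spanned by the unit and by elements $b\in F^iB$ which are homogeneous of degree $i$ modulo $n-2$, where $i\geq1$. Let $b$ and $b'$ be two such elements, with indices $i$ and $i'$. Since $R$ is graded commutative, we have $[b,b']\in F^{i+i'+1}B$. This commutator has degree $i+i'$ modulo $n-2$, so in fact
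\[
[b,b']\in F^{i+i'+n-2}B\subset F^nB .
\]
This proves the claim.

Finally let $b\in I$ be non-zero. By Poincar\'e duality in $R$, some product $bb'$ spans the one-dimensional space $F^nB$. Hence $F^nB\subset I$.
\end{proof}

\subsection{The class is a root}

\begin{thm}\label{thm:algroot}
Let $E$ be a twisted module satisfying \eqref{eq:hyp}. Then $\alpha=[E]$ is a root. If it is a real root, then $\dim R=2$.
\end{thm}
\begin{proof}
Choose a $\Q$-linear injection of $\Q^{Q_0}/\Q\alpha$ into $\C$. This gives $\lambda\in\C^{Q_0}$ such that
\begin{equation}\label{eq:generic}
\{\beta\in\Z^{Q_0}\mid\lambda\cdot\beta=0\}=\Q\alpha\cap\Z^{Q_0}.
\end{equation}
Let $\tilde E$ be the $\lambda$-twisted module of Lemma~\ref{lma:deform}. Replace it by a minimal model, and let $M$ be the underlying $\Z/2$-graded $\Pi^\lambda$-module. Since $B\neq0$, we have $M\neq0$.

By \eqref{eq:generic} and Theorem~\ref{thm:CB}, the dimension vector of each composition factor of $M$ is a positive root lying in $\Q\alpha$. Hence $\alpha\neq0$, and the line $\Q\alpha$ contains a positive root $\beta$. If $\beta$ is imaginary, then $\alpha$ is an imaginary root by (R1), and we are done.

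Suppose that $\beta$ is real. Then every composition factor of $M$ has dimension vector $\beta$. Let $S$ and $S'$ be two of them, viewed as $\lambda$-twisted modules in even degree with $h=0$. Lemma~\ref{lma:hom}(1) gives
\[
\dim\Hom_{\Pi^\lambda}(S,S')+\dim\Hom_{\Pi^\lambda}(S',S)-\dim\sH^1(S,S')=(\beta,\beta)=2 .
\]
By Schur's lemma it follows that $S\cong S'$ and that $S$ has no self-extensions. Therefore $M\cong S\otimes U$ for a $\Z/2$-graded vector space $U$, and
\[
\alpha=(\sdim U)\,\beta,\qquad A=\sH^0(\tilde E,\tilde E)=\End(U),\qquad\sH^1(\tilde E,\tilde E)=0 .
\]

The odd functional $\theta$ of Lemma~\ref{lma:hom}(3) can be written as $\theta(f)=\str(\eta f)$ for a unique odd $\eta\in\End(U)$. Thus $\ker\partial$ is the graded centralizer of $\eta$ in $\End(U)$. By Lemma~\ref{lma:hom}(2) this centralizer is a quotient of $B$. It is a proper quotient, because $\dim\coker\partial=\dim\ker\partial>0$. By Lemma~\ref{lma:B} the centralizer is therefore local and graded commutative.

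Let $\sigma$ be the parity operator on $U$. The odd element $\sigma\eta$ anticommutes with $\eta$, so it belongs to the centralizer and has square zero. Since $(\sigma\eta)^2=-\eta^2$, the pair $(U,\eta)$ is a $\Z/2$-graded complex. It is indecomposable, because the centralizer is local. So either $\dim U=1$, or $U$ is a two-dimensional acyclic complex.

The second case would give $\alpha=0$, which we have excluded. Hence $\dim U=1$ and $\alpha=\pm\beta$. Lemma~\ref{lma:hom}(2) now gives $\dim R=\dim B=2$.
\end{proof}

\begin{thm}\label{thm:root}
Let $n\geq4$ be even and let $L\subset X_Q$ be a brane. Then either $[L]$ is a real root and $L$ is a rational homology sphere, or $[L]$ is an imaginary root and $\chi(L)\leq0$. Every real root is the class of a Lagrangian sphere.
\end{thm}
\begin{proof}
Apply Theorem~\ref{thm:algroot} to $E_L$. If $[L]$ is a real root, then $H^\ast(L;\C)$ is two-dimensional. If $[L]$ is an imaginary root, then $\chi(L)=([L],[L])\leq0$ by \eqref{eq:euler} and (R1).

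By \eqref{eq:euler} and \eqref{eq:twist}, the Dehn twist $\tau_v$ acts on classes as the reflection in $\alpha_v$. Every real root is therefore the class of an iterated Dehn twist of a zero section.
\end{proof}

\section{Lagrangian spheres}\label{sec:spheres}

In this section $n\geq2$ is arbitrary, and all twisted modules are $\Z$-graded and minimal. We call $E$ \emph{spherical} if $\dim\Hom^\ast(E,E)=2$. The functors $T_v^{\pm1}$ preserve this property. We keep the notation $A$ and $\theta$ from Lemma~\ref{lma:hom}, and we write $m=m(E)=\sum_vm_v\alpha_v$.

\begin{lma}\label{lma:rigid}
If $E$ is spherical, then $\sH^1(E,E)=0$ and $(m,m)=2\dim A$. The radical of the bilinear form $\theta([\,\cdot\,,\cdot\,])$ on $A$ is spanned by the identity.
\end{lma}
\begin{proof}
The identity lies in $\ker\partial$. By Lemma~\ref{lma:hom} we have $2=2\dim\ker\partial+\dim\sH^1(E,E)$, and all three statements follow from the same lemma.
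\end{proof}

\subsection{The effect of one twist}
Fix a vertex $v$. Let $U_v=\sH^0(S_v,E)$ be the space of vectors in $V_v$ killed by all arrows. Let $U'_v=\sH^0(E,S_v)$ be the space of linear forms on $V_v$ which vanish on the images of all arrows. For $u\in U_v$ and $u'\in U_v'$, the rank one map $uu'$ belongs to $A$. In this way we regard $U_v\otimes U'_v$ as a subspace of $A$.

Put $k_v=\dim U_v$, $k'_v=\dim U'_v$ and $\ell_v=\dim\sH^1(S_v,E)$. By Lemma~\ref{lma:hom}(1),
\begin{equation}\label{eq:local}
k_v+k'_v-\ell_v=(m,\alpha_v).
\end{equation}

\begin{lma}\label{lma:twist}
We have
\[
m(T_vE)=m+(\ell_v+k'_v-k_v)\alpha_v,\qquad m(T_v^{-1}E)=m+(\ell_v+k_v-k'_v)\alpha_v .
\]
\end{lma}
\begin{proof}
For both pairs $(S_v,E)$ and $(E,S_v)$, the map $\partial$ is given up to signs by the pairing $(u,u')\mapsto u'(hu)$. Let $r$ be the rank of this pairing. By Lemma~\ref{lma:hom} and \eqref{eq:pairing}, the spaces $\Hom^\ast(S_v,E)$ and $\Hom^\ast(E,S_v)$ both have dimension
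\[
f=k_v+k'_v+\ell_v-2r .
\]

Represent the classes in $\Hom^\ast(S_v,E)$ by cocycles and form the first cone in \eqref{eq:twist}. Its underlying space is $V$ together with $f$ new generators at the vertex $v$. The component $\delta_0$ of its differential maps the new generators onto $\ker\partial\subset U_v$, which has dimension $k_v-r$. By Lemma~\ref{lma:minimal}, the dimension at $v$ changes by
\[
f-2(k_v-r)=\ell_v+k'_v-k_v .
\]
For the second cone, $\delta_0$ has rank $k'_v-r$, and the change is $f-2(k'_v-r)=\ell_v+k_v-k'_v$.
\end{proof}

We say that $E$ is \emph{reduced at $v$} if neither $T_v$ nor $T_v^{-1}$ decreases $m_v$. By Lemma~\ref{lma:twist} this means that
\begin{equation}\label{eq:reduced}
|k_v-k'_v|\leq\ell_v .
\end{equation}

\subsection{A lower bound for the Cartan norm}

\begin{lma}\label{lma:nosummand}
Suppose that $E$ is spherical, that $\dim V>1$, and that $E$ is reduced at $v$. Then $u'(u)=0$ for all $u\in U_v$ and $u'\in U'_v$.
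\end{lma}
\begin{proof}
Suppose not. Then a shift of $S_v$ is a direct summand of the graded $\Pi^0$-module $V$. Hence $\sH^1(S_v,E)$ is a direct summand of $\sH^1(E,E)$, which vanishes by Lemma~\ref{lma:rigid}. So $\ell_v=0$, and $k_v=k'_v$ by \eqref{eq:reduced}.

Define two linear maps $D,N\colon U_v\to(U'_v)^\vee$ by
\[
D(u)(u')=\theta(uu'),\qquad N(u)(u')=u'(u).
\]
They have degrees $1-n$ and $0$ respectively, and $N\neq0$ by assumption. An element $\psi\in A$ acts on $U_v$ by $L_\psi u=\psi u$, and on $(U'_v)^\vee$ by $(R_\psi\phi)(u')=\phi(u'\psi)$. These actions satisfy
\begin{equation}\label{eq:intertwine}
R_\psi N=NL_\psi .
\end{equation}
View an element $z\in U_v\otimes U'_v\subset A$ as a linear map $(U'_v)^\vee\to U_v$. Checking on rank one elements gives
\begin{equation}\label{eq:traces}
\theta(\psi z)=\Tr(DL_\psi z),\qquad\theta(z\psi)=\Tr(R_\psi Dz),
\end{equation}
where $\Tr$ is the ordinary trace. In each of two cases we find an element of the radical which contradicts Lemma~\ref{lma:rigid}.

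Suppose first that $D$ is not invertible. Since $k_v=k'_v$, there are non-zero homogeneous elements $u\in U_v$ and $u'\in U'_v$ such that $Du=0$ and $u'$ annihilates the image of $D$. For $z=uu'$, both expressions in \eqref{eq:traces} vanish for all $\psi$. So $z$ lies in the radical. But $z$ has rank one and $\dim V>1$, so $z$ is not a multiple of the identity.

Suppose now that $D$ is invertible, and put $z=D^{-1}ND^{-1}$. This element is non-zero and has even degree $2(n-1)$. By \eqref{eq:intertwine} and \eqref{eq:traces},
\[
\theta(z\psi)=\Tr(R_\psi ND^{-1})=\Tr(NL_\psi D^{-1})=\Tr(DL_\psi D^{-1}ND^{-1})=\theta(\psi z).
\]
So $z$ lies in the radical. It is not a multiple of the identity, because its degree is not zero.
\end{proof}

For a vertex $v$ we write $p_v=\max\{(m,\alpha_v),0\}$.

\begin{lma}\label{lma:lower}
Suppose that $E$ is spherical, that $\dim V>1$, and that $E$ is reduced at every vertex of a subset $J\subset Q_0$. Then
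\[
(m,m)\geq2+\sum_{j\in J}p_j^2 .
\]
\end{lma}
\begin{proof}
For $j\in J$, the relations \eqref{eq:local} and \eqref{eq:reduced} give $(m,\alpha_j)\leq2\min\{k_j,k'_j\}$. Hence the subspace
\[
I=\bigoplus_{j\in J}U_j\otimes U'_j\subset A
\]
has dimension at least $\frac14\sum_{j\in J}p_j^2$.

The product of any two elements of $I$ is zero. This is clear for summands at different vertices, and it follows from Lemma~\ref{lma:nosummand} at a single vertex. So $I$ is isotropic for the form $\theta([\,\cdot\,,\cdot\,])$, and it does not contain the identity.

By Lemma~\ref{lma:rigid}, the subspace $I$ meets the radical trivially. Its orthogonal complement therefore has dimension $\dim A-\dim I$, and it contains $I\oplus\C\id$. We conclude that $\dim A\geq1+2\dim I$. The result follows from $(m,m)=2\dim A$.
\end{proof}

\subsection{An upper bound for the Cartan norm}
Let $\mathcal K$ be the set of connected subsets of $Q_0$ on which the Cartan form is not positive definite. For each $K\in\mathcal K$ fix a vector $\gamma_K$ as in (R2). Define
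\[
\Omega=\{y\in\R_{\geq0}^{Q_0}\mid y\cdot\gamma_K\geq1\text{ for all }K\in\mathcal K\},\qquad
\mu(m)=\min_{y\in\Omega}y\cdot m ,
\]
for $m\in\Z_{\geq0}^{Q_0}$. The set $\Omega$ is a non-empty rational polyhedron contained in an orthant. The minimum is therefore attained at one of its finitely many vertices. Consequently the values of $\mu$ are non-negative rational numbers with a common denominator.

\begin{lma}\label{lma:upper}
Suppose that $Q$ is $A_3$-free. Let $m\in\Z_{\geq0}^{Q_0}$, let $y\in\Omega$ satisfy $y\cdot m=\mu(m)$, and let $J=\{v\mid y_v=0\}$. Then
\[
(m,m)\leq\sum_{j\in J}p_j^2 .
\]
\end{lma}
\begin{proof}
The set $J$ contains no $K\in\mathcal K$, since otherwise $y\cdot\gamma_K=0$. By (R2), every connected component of $J$ is a Dynkin diagram. A Dynkin diagram with at least three vertices contains a full subgraph of type $A_3$, so each component of $J$ has type $A_1$ or $A_2$. The Cartan matrices of these types have no eigenvalue smaller than $1$. Hence
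\begin{equation}\label{eq:eigen}
(u,u)\geq\sum_{j\in J}u_j^2\qquad\text{for all }u=\sum_{j\in J}u_j\alpha_j .
\end{equation}

Since $y$ minimizes $y\cdot m$ on $\Omega$, linear programming duality expresses $m$ as a non-negative combination of the inward normals of the constraints that are active at $y$. Thus
\[
m=\gamma+u,\qquad\gamma=\sum_{K\in\mathcal K}t_K\gamma_K,\qquad u=\sum_{j\in J}u_j\alpha_j ,
\]
with $t_K\geq0$ and $u_j\geq0$. The vector $\gamma$ has non-negative coefficients and satisfies $(\gamma,\alpha_v)\leq0$ for all $v$, so $(\gamma,\gamma)\leq0$. Using \eqref{eq:eigen} we obtain
\[
(m,m)=(\gamma,\gamma)+2(m,u)-(u,u)\leq\sum_{j\in J}\big(2p_ju_j-u_j^2\big)\leq\sum_{j\in J}p_j^2 .\qedhere
\]
\end{proof}

\subsection{The classification}

\begin{thm}\label{thm:algspheres}
Let $n\geq2$ and let $Q$ be $A_3$-free. Every spherical twisted module is isomorphic to a shift of $T_{v_1}^{\pm1}\cdots T_{v_r}^{\pm1}(S_v)$ for some vertices $v,v_1,\dots,v_r$.
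\end{thm}
\begin{proof}
Consider the orbit of the given module under the group generated by the $T_v$. Since the values of $\mu$ are non-negative and discrete, the orbit contains an object $E_0$ for which $\mu(m(E_0))$ takes its smallest value $\mu_0$. Choose $y\in\Omega$ with $y\cdot m(E_0)=\mu_0$, and let $J=\{v\mid y_v=0\}$.

Among the objects obtained from $E_0$ by applying the functors $T_j^{\pm1}$ with $j\in J$, choose one for which $\sum_vm_v$ is smallest. Call it $E=(V,\delta)$, and put $m=m(E)$. By Lemma~\ref{lma:twist}, the object $E$ is reduced at every vertex of $J$.

The same lemma shows that $m$ and $m(E_0)$ agree outside $J$. Hence
\[
\mu_0\leq\mu(m)\leq y\cdot m=y\cdot m(E_0)=\mu_0 .
\]
So $y\cdot m=\mu(m)$, and Lemma~\ref{lma:upper} gives $(m,m)\leq\sum_{j\in J}p_j^2$. If $\dim V>1$, this contradicts Lemma~\ref{lma:lower}. Therefore $\dim V=1$, which means that $E$ is a shift of some $S_v$.
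\end{proof}

\begin{thm}\label{thm:spheres}
Let $n\geq3$ and let $Q$ be $A_3$-free. Every spin Lagrangian rational homology sphere $L\subset X_Q$ is isomorphic in the Fukaya category to a shift of an iterated Dehn twist of a zero section.
\end{thm}
\begin{proof}
Since $H^1(L;\R)=0$, the Lagrangian $L$ is exact and admits a grading. Its module $E_L$ is spherical. Apply Theorem~\ref{thm:algspheres} and the dictionary of Section~\ref{sec:geometry}.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The topology of Lagrangians in plumbings}

\begin{cor}\label{cor:topology}
Let $n\geq4$ be even, let $Q$ be any quiver without loops, and let $L\subset X_Q$ be a brane.
\begin{enumerate}
\item The class $[L]$ is non-zero. Its coefficients all have the same sign, and its support is connected.
\item We have $\chi(L)\leq2$. If $\chi(L)>0$, then $L$ is a rational homology sphere.
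\item If $Q$ is a Dynkin quiver, then $L$ is a rational homology sphere.
\end{enumerate}
\end{cor}
\begin{proof}
Every root has the properties listed in (1), and Dynkin quivers have no imaginary roots. All three statements therefore follow from Theorem~\ref{thm:root}.
\end{proof}

By (2), a closed connected spin $n$-manifold with no odd-degree rational cohomology has no Lagrangian embedding in any $X_Q$, unless it is a rational homology sphere. Such an embedding would automatically be exact and of Maslov class zero. This excludes products of two or more even-dimensional spheres, the spaces $\C P^{2k+1}$ for $k\geq1$, and all simply connected spin four-manifolds with $b_2>0$.

\begin{ex}
The condition of being a real root is stronger than the condition on self-intersection numbers. Let $Q$ be a tree containing an affine Dynkin diagram with null root $\gamma$. Suppose that $v$ is a vertex which is neither in that diagram nor adjacent to it. Then $\alpha=\alpha_v+\gamma$ is primitive and satisfies $(\alpha,\alpha)=2$, as the class of a Lagrangian sphere must. Its support is disconnected, so $\alpha$ is not the class of any brane.
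\end{ex}

\subsection{Symplectomorphisms}
Let $\Aut(Q)$ denote the automorphism group of the underlying graph of $Q$, acting on $\Z^{Q_0}$ by permuting the basis. In the next statement no condition at infinity is imposed on symplectomorphisms.

\begin{cor}\label{cor:monodromy}
Let $n\geq4$ be even, and let $Q$ and $Q'$ be connected quivers without loops.
\begin{enumerate}
\item If $X_Q$ and $X_{Q'}$ are symplectomorphic, then $Q$ and $Q'$ have isomorphic underlying graphs.
\item The image of the symplectomorphism group of $X_Q$ in $GL(H_n(X_Q;\Z))$ contains $W$ and is contained in $\pm W\cdot\Aut(Q)$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\varphi\colon X_Q\to X_{Q'}$ be a symplectomorphism. By \eqref{eq:euler}, the intersection form agrees with the Cartan form up to a sign depending only on $n$. So $\varphi_\ast$ is an isometry of root lattices. Both $\varphi$ and $\varphi^{-1}$ preserve the property of being a Lagrangian sphere. By Theorem~\ref{thm:root}, the map $\varphi_\ast$ is therefore a bijection between the sets of real roots.

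An isometry which identifies the real roots of two irreducible root systems of finite rank takes the simple roots of the first to a Weyl group translate of the simple roots of the second, up to a common sign \cite[Theorem 4.1]{HRT}. This proves (1) and the upper bound in (2). The Dehn twists $\tau_v$ generate $W$ on homology, which gives the lower bound.
\end{proof}

\subsection{Dehn twists in $A_3$-free plumbings}

\begin{cor}
Let $n\geq3$ and let $Q$ be $A_3$-free.
\begin{enumerate}
\item The spherical twist along any Lagrangian sphere in $X_Q$ is conjugate to one of the $T_v$ by a product of the $T_w^{\pm1}$. In particular, the twists along the zero sections generate the same group of autoequivalences as the twists along all Lagrangian spheres.
\item If $n$ is even, every brane with positive Euler characteristic is isomorphic in the Fukaya category to a shift of an iterated Dehn twist of a zero section.
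\end{enumerate}
\end{cor}
\begin{proof}
For an autoequivalence $\Phi$, the twist along $\Phi(S_v)$ is $\Phi T_v\Phi^{-1}$, and it does not change when the object is shifted. So (1) follows from Theorem~\ref{thm:spheres}. For (2), combine Theorem~\ref{thm:spheres} with Corollary~\ref{cor:topology}(2).
\end{proof}

\begin{thebibliography}{CBVdB04}

\bibitem[AS12]{AS} M.~Abouzaid and I.~Smith, \emph{Exact Lagrangians in plumbings}, Geom. Funct. Anal. 22 (2012).

\bibitem[Asp23]{Asp} J.~Asplund, \emph{Simplicial descent for Chekanov--Eliashberg dg-algebras}, J. Topol. 16 (2023), arXiv:2112.01915.

\bibitem[BDL23]{BDL} A.~Bapat, A.~Deopurkar and A.~Licata, \emph{Spherical objects and stability conditions on 2-CY quiver categories}, Math. Z. 303 (2023).

\bibitem[BEE12]{BEE} F.~Bourgeois, T.~Ekholm and Y.~Eliashberg, \emph{Effect of Legendrian surgery}, Geom. Topol. 16 (2012).

\bibitem[CDGG24]{CDGG} B.~Chantraine, G.~Dimitroglou Rizell, P.~Ghiggini and R.~Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

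\bibitem[CB01]{CB} W.~Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. 126 (2001).

\bibitem[CBVdB04]{CBVdB} W.~Crawley-Boevey and M.~Van den Bergh, \emph{Absolutely indecomposable representations and Kac--Moody Lie algebras}, Invent. Math. 155 (2004).

\bibitem[GPS24]{GPS} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).

\bibitem[HW22]{HW} W.~Hara and M.~Wemyss, \emph{Spherical and simple-minded objects}, preprint (2022).

\bibitem[HRT97]{HRT} R.~B.~Howlett, P.~J.~Rowley and D.~E.~Taylor, \emph{On outer automorphism groups of Coxeter groups}, Manuscripta Math. 93 (1997).

\bibitem[HMS08]{HMS} D.~Huybrechts, E.~Macr\`i and P.~Stellari, \emph{Stability conditions for generic K3 categories}, Compos. Math. 144 (2008).

\bibitem[IU05]{IU} A.~Ishii and H.~Uehara, \emph{Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces}, J. Differential Geom. 71 (2005).

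\bibitem[JKL26]{JKL} W.~Jeong, D.~Karabas and S.~Lee, \emph{Proper modules over Ginzburg dg algebras and compact Fukaya categories of plumbings}, arXiv:2605.08969.

\bibitem[Kac90]{Kac} V.~G.~Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[KL24]{KL} D.~Karabas and S.~Lee, \emph{The wrapped Fukaya category of plumbings}, arXiv:2405.10783.

\bibitem[KS24]{KS} A.~Keating and I.~Smith, \emph{Symplectomorphisms and spherical objects in the conifold smoothing}, Compos. Math. 160 (2024).

\bibitem[Li19]{Li} Y.~Li, \emph{Exact Calabi--Yau categories and odd-dimensional Lagrangian spheres}, arXiv:1907.09257.

\bibitem[Muk87]{Muk} S.~Mukai, \emph{On the moduli space of bundles on K3 surfaces I}, in: Vector bundles on algebraic varieties, Tata Institute of Fundamental Research, 1987.

\bibitem[Rit10]{Rit} A.~F.~Ritter, \emph{Deformations of symplectic cohomology and exact Lagrangians in ALE spaces}, Geom. Funct. Anal. 20 (2010).

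\bibitem[Sei08]{SeiBook} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem[Sei12]{SeiAm} P.~Seidel, \emph{Lagrangian homology spheres in $(A_m)$ Milnor fibres via $\C^\ast$-equivariant $A_\infty$-modules}, Geom. Topol. 16 (2012).

\bibitem[ST01]{ST} P.~Seidel and R.~Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001).

\end{thebibliography}
\end{document}
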